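\documentclass[a4paper,twoside]{article}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{step}{Step}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}

\newcommand{\restrict}{\mathop{\llcorner}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\I}{\mathbf I}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathbf N}
\newcommand{\E}{\mathbb E}
\newcommand{\loc}{\textup{loc}}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\spt}{spt}
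\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Lip}{Lip}

\title{Lifting integral chains with coefficients in a complete normed
commutative group, and the ratio of integral to real least area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose $K$ is a discrete subgroup of a complete normed commutative group $G$
and $K$ or $G/K$ is bounded. We prove that every integral $G/K$ chain in
Euclidean space is the reduction of an integral $G$ chain, with control of the
masses of the chain and of its boundary. The constant depends logarithmically
on the pair $(G,K)$, and this is optimal. For $(G,K)=(\R,\Z)$, it follows that
the least mass of an integral current with given boundary is at most a
dimensional constant times the least mass of a normal current with that
boundary. This answers a long-standing question and makes R.\ Young's theorem
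on chains modulo $d$ uniform in $d$. The proof is elementary.
\end{abstract}

\paragraph{MSC-classes 2020} 49Q15 (Primary); 49Q20, 28A75 (Secondary).

\tableofcontents

\section{Introduction}

In this introduction, \emph{$m$, $n$, and $d$ are positive integers, $U$ is an
open subset of $\R^n$, $K$ is a subgroup of a complete normed commutative group
$G$, and $q:G\to G/K$ is the quotient map.} We call $(G,K)$ \emph{admissible
with bounds $(\delta,\Delta)$} if $\delta$ and $\Delta$ are positive real
numbers such that
\begin{quote}
every nonzero member of $K$ has norm at least $\delta$, and the norm is bounded
by $\Delta$ on $K$ or on $G/K$.
\end{quote}
The pairs $(\R,\Z)$ and $(\Z,d\Z)$ are admissible with $\Delta/\delta=1/2$.
Every pair with finite $K$ is admissible.

\subsection{Overview}

U.\ Menne and C.\ Scharrer \cite{MS} construct the group $\I_m^\loc(U,G)$ of
locally integral $G$ chains as a closure of the \emph{simple} chains, that is,
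of the finite sums of locally integral currents multiplied by members of $G$.
Their main theorem \cite[5.13]{MS} shows that these groups form a chain complex
with the usual operations. By construction, the reduction of coefficients
$q_*:\I_m^\loc(U,G)\to\I_m^\loc(U,G/K)$ has dense image. Whether it is onto is a
quantitative question. For compactly supported chains and the pair $(\Z,d\Z)$,
they quote the affirmative answer of R.\ Young \cite{You18}. We settle the
question for all admissible pairs.

\begin{thmA}[see \ref{thm:main} and \ref{cor:exact}]
There is a number $\Gamma$, depending only on $n$, with the following property.
If $(G,K)$ is admissible with bounds $(\delta,\Delta)$ and
$A\in\I_m(\R^n,G/K)$, then $A=q_*Z$ for some $Z\in\I_m(\R^n,G)$ with
\[
\M(Z)\le\Gamma\log(2+\Delta/\delta)\,\M(A),\qquad
\M(\partial Z)\le\Gamma\log(2+\Delta/\delta)\,\M(\partial A).
\]
Moreover, the sequence
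\[
0\to\I_m^\loc(U,K)\to\I_m^\loc(U,G)\to\I_m^\loc(U,G/K)\to0
\]
is exact, and so is the corresponding sequence of locally flat chains.
\end{thmA}

The logarithm cannot be replaced by a function of slower growth, and the
estimate fails if the boundedness hypothesis is dropped, see
\ref{thm:optimal}. The pair $(\R,\Z)$ gives the following statement on
classical currents.

\begin{thmB}[see \ref{thm:ratio} and \ref{cor:flat}]
There is a number $\Gamma$, depending only on $n$, with the following property.
If $T$ is an $m$ dimensional normal current in $\R^n$ and $\partial T$ is an
integral current, then there is an integral current $R$ with
\[
\partial R=\partial T,\qquad \M(R)\le\Gamma\,\M(T).
\]
Moreover, the integral and the real flat norm are equivalent on integral flat
chains.
\end{thmB}

In particular, the least area bounded by $d$ times a cycle is at least
$d/\Gamma$ times the least area bounded by the cycle.

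\subsection{Outline by section}

\subsubsection*{Preliminaries}

The main work concerns cycles in the cubical grid. We coarsen such a cycle
repeatedly, each time onto a randomly translated grid. Two kinds of irregularity
may occur: \emph{losses}, where parallel cells merge, and \emph{junctions},
where three or more sheets meet. In \ref{thm:packing}, we bound their expected
total over all scales by the mass. For losses, this is a telescoping sum. For
junctions, it rests on an inequality modelled on the Euler characteristic of a
graph.

\subsubsection*{Labels}

We next attach to each cell with large coefficient a \emph{label}, which records
an orientation and an approximate value of the coefficient. Outside a set of
controlled size, labels are to be consistent between neighbouring cells and
between consecutive scales. We proceed from coarse to fine scales in three
steps.

\begin{step}[refinement]
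Where losses and junctions are small, consistent labels pass to the next finer
scale, see \ref{lemma:refine}.
\end{step}

\begin{step}[relabelling]
In such regions, most small boxes also admit consistent labels of their own, see
\ref{lemma:walls}. Here we coarsen anisotropically, so that the cycle becomes a
coordinate plane in most places.
\end{step}

\begin{step}[contraction]
Relabelling near each inconsistency at least halves its weight from one scale to
the next. The total weight is therefore summable, see \ref{thm:labels}.
\end{step}

\subsubsection*{Cubical cycles}

In \ref{thm:cubical}, we combine labels at about $\log(2+\Delta/\delta)$ levels
of precision to lift a cubical cycle. The groups $G$ and $K$ first enter here.

\subsubsection*{Integral chains}

We pass from cubical cycles to integral chains and prove Theorem A. For bounded
discrete coefficient groups, we also strengthen the density of simple chains to
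a series representation with mass bounds, see \ref{cor:series}.

\subsubsection*{Classical coefficient groups}

We deduce Theorem B and the uniform estimate for chains modulo $d$.

\subsubsection*{Optimality}

An example in the plane shows that the logarithm is needed.

\subsection{Remarks}

\paragraph{Background}
Integral and real least area agree in codimension one, see H.\ Federer
\cite{Fed74}. Examples of L.\,C.\ Young \cite{You63}, F.\ Morgan \cite{Mor84},
and B.\ White \cite{Whi84} show that they differ for curves in $\R^4$. Whether
their ratio is bounded is asked in \cite[Problem 1.13]{Bro86}. G.\ Alberti and
A.\ Marchese \cite[\S\,5]{AM} relate this \emph{bounded ratio property} to the
lifting of flat $\R/\Z$ chains of finite mass, and they obtain such lifts in
dimensions $0$, $1$, $n-1$, and $n$.

\paragraph{R.\ Young's approach}
The closest earlier result is \cite[Theorem 1.1]{You18}: a cycle modulo $d$ lifts
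to an integral cycle whose mass is larger by at most a factor depending on $d$,
$m$, and $n$. The introduction of that paper leaves open the boundedness of the
above ratio and the relation between the two flat norms. Its proof decomposes the
cycle into uniformly rectifiable pieces and applies the corona decomposition of
G.\ David and S.\ Semmes \cite{DS91}. We take from it the plan of adding up one
correction per scale, and our labels play the role of its stopping-time regions.
We use neither its results nor uniform rectifiability.

\paragraph{Other sources}
Averaging over translated grids is as in B.\ White's deformation theorem
\cite{Whi99}. Packing estimates obtained from multiple points in the fibres of
projections are familiar in quantitative rectifiability, see for instance
T.\ Orponen \cite{Orp21}. Cutting at a random level is the device used by
J.\ D\'avila and R.\ Ignat \cite{DI03} to lift circle valued functions. The
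example in \ref{thm:optimal} was suggested by the work of A.\ Naor and
G.\ Schechtman \cite{NS07} on planar transportation cost.

\paragraph{Possible continuation}
We do not determine the best value of $\Gamma$. In particular, we do not know
whether, for fixed $m$, it can be chosen independently of $n$ in Theorem B.

\section{Notation}\label{sec:notation}

We follow \cite{Fed69} for currents and \cite{MS} for $G$ chains. Thus,
$\mathscr R_m(\R^n,G)$ and $\I_m(\R^n,G)$ consist of the compactly supported
rectifiable and integral $G$ chains, and $\I_m(\R^n,\Z)$ is identified with the
group $\I_m(\R^n)$ of integral currents. We write $\partial$ for $\partial_G$
and let $\M(S)=\|S\|(\R^n)$ and $\N(S)=\M(S)+\M(\partial S)$. From now on, a
\emph{simple} chain is a finite sum $\sum Q_i\cdot g_i$ with $Q_i\in\I_m(\R^n)$
and $g_i\in G$. We use the following facts from \cite{MS}.
\begin{enumerate}
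\item[(a)] Lipschitz push forward, Cartesian product with an integral current,
and restriction to almost every superlevel set of a Lipschitz function preserve
integral chains and simple chains. They obey the usual boundary and homotopy
formulae and the mass estimates given by the area and coarea formulae
\cite[4.6--4.8, 5.10, 5.13, 5.16]{MS}. In particular, chains may be retracted onto
a closed ball without increasing mass, and a cycle of positive dimension bounds
its cone.
\item[(b)] Simple chains are $\M$ dense in $\mathscr R_m(\R^n,G)$. The integral
$G$ chains supported in a closed ball form an $\N$ complete group, in which the
simple ones are dense \cite[5.5, 5.11, 5.15]{MS}.
\item[(c)] The canonical map $\I_m(\R^n)\otimes G\to\I_m(\R^n,G)$ is injective
\cite[5.4, 5.6]{MS}.
\end{enumerate}

A Lipschitz homomorphism $h$ of coefficient groups induces a homomorphism $h_*$
of rectifiable chains with $h_*(Q\cdot g)=Q\cdot h(g)$ and
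$\|h_*S\|\le(\Lip h)\|S\|$. By density, $h_*$ preserves integral chains and
commutes with $\partial$ and with the operations in (a). We regard $K$ chains as
$G$ chains.

Suppose $(G,K)$ is admissible, and give $G/K$ the quotient norm. Each $a\in G/K$
has a preimage of norm at most $2|a|$. If $|a|<\delta/2$, it has exactly one
preimage of norm less than $\delta/2$, and that norm is $|a|$. As $q$ is a local
isometry, such preimages can be chosen in a Borel way on separable sets. Hence
\begin{enumerate}
\item[(d)] each $A\in\mathscr R_m^\loc(U,G/K)$ equals $q_*T$ for some
$T\in\mathscr R_m^\loc(U,G)$ with $\|T\|\le2\|A\|$, and the kernel of $q_*$ on
$\mathscr R_m^\loc(U,G)$ is $\mathscr R_m^\loc(U,K)$.
\end{enumerate}

The letter $C$ denotes positive numbers depending only on $n$, which may change
from line to line, and $C_L$ may also depend on $L$. Expectation is denoted by
$\E$. Distances in $\Z^n$ refer to the maximum norm.

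\section{Preliminaries}

In this section and the next, $1\le m<n$ and $H$ is a normed commutative group.

\begin{miniremark}\label{mini:cells}
A \emph{cell} is a product of $n$ factors of the form $\{z\}$ or $[z,z+1]$ with
$z\in\Z$, with its standard orientation. Its \emph{type} is the set of indices of
the factors of the second kind. An \emph{$l$ chain over} a commutative group is a
finitely supported function $A$ on the $l$ dimensional cells. Then
$\partial A(\tau)$ is a signed sum of the values of $A$ on the \emph{cofaces} of
$\tau$, that is, on the at most $2n$ cells of dimension $l$ containing $\tau$.
Over a normed group, we let $\M(A)=\sum_\sigma|A(\sigma)|$.

A \emph{box} is a product of $n$ finite nonempty intervals of integers, and its
\emph{sides} are their cardinalities. A cell \emph{meets} a box if it has a
vertex in it. An \emph{$l$ stack} is a set of $l$ cells of a common type $I$,
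obtained by fixing the factors with index in $I$ and letting each other factor
range over a finite nonempty interval of integers. The cardinalities of these
intervals are the \emph{sides} of the stack. We regard single cells as stacks and
write $A(s)=\sum_{\sigma\in s}A(\sigma)$ for sets $s$ of cells.

A \emph{coarsening} is a product $f$ of $n$ nondecreasing maps of $\Z$ onto $\Z$.
It maps each cell onto a cell, possibly of lower dimension. The vertices mapped
onto a vertex $v$ form the \emph{box over $v$}. The $l$ cells mapped onto an $l$
cell $\rho$ form the \emph{stack $s$ over $\rho$}, and $(f_\#A)(\rho)=A(s)$
defines a chain map $f_\#$. Every box and every stack arises in this way. If $t$
is the stack over an $m-1$ cell $\tau$, then the \emph{faces} of $t$ are the
stacks over the cofaces of $\tau$; they depend only on $t$.

A \emph{random coarsening of period $N$} has components
$z\mapsto\lfloor(z-a_i)/N\rfloor$, with $a_1,\dots,a_n$ independent and uniform
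in $\{0,\dots,N-1\}$. The composition of independent random coarsenings of
periods $N$ and $N'$ is a random coarsening of period $NN'$.
\end{miniremark}

\begin{definition}\label{def:eta}
For $a\in H$, let $\phi(a)=1-\exp(-|a|)$. Then
$\phi(-a)=\phi(a)\le\min\{1,|a|\}$, we have $|a|\le2\phi(a)$ if $\phi(a)\le1/2$,
and
\begin{equation}\label{eq:phi}
\phi(a+b)\le\phi(a)+\phi(b)-\phi(a)\phi(b).
\end{equation}
Suppose $A$ is an $m$ cycle over $H$. The \emph{loss} of an $m$ stack $s$ is
\[
\ell(s)=\sum_{\sigma\in s}\phi(A(\sigma))-\phi(A(s)).
\]
For an $m-1$ stack $t$, let $p_1\ge p_2\ge p_3\ge\cdots$ be the numbers
$\phi(A(s))$ belonging to the faces $s$ of $t$. The \emph{junction} of $t$ is
\[
j(t)=\Big(\tfrac12\sum_ip_i\Big)^2-p_1^2.
\]
For a box $R$, let $\eta(A,R)$ be the largest loss or junction of a stack all of
whose cells meet $R$.
\end{definition}

\begin{lemma}\label{lemma:basic}
Suppose $A$ is an $m$ cycle over $H$.

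Then, the following four statements hold.
\begin{enumerate}
\item\label{it:loss} The loss is nonnegative and increases with the stack. If
$s_1$ and $s_2$ are disjoint subsets of an $m$ stack $s$ and $a_i=A(s_i)$, then
\[
\phi(a_1)\phi(a_2)\le\phi(a_1)+\phi(a_2)-\phi(a_1+a_2)\le\ell(s).
\]
\item\label{it:three} For every $m-1$ stack $t$, we have
$p_1\le\frac12\sum_ip_i$, $p_1\le2np_2$, and $j(t)\ge p_1p_2p_3$.
\item\label{it:split} If an $m-1$ stack $t$ is the disjoint union of two stacks
$t^-$ and $t^+$, then
\[
j(t^-)+j(t^+)\le j(t)+5n\sum_{s\textup{ face of }t}\ell(s).
\]
\item\label{it:mono} If $f$ is a coarsening and $R$ and $R'$ are boxes with
$f^{-1}[R']\subset R$, then $\eta(f_\#A,R')\le\eta(A,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements \eqref{it:loss} and \eqref{it:mono} follow from \eqref{eq:phi} by
grouping cells.

Since $A$ is a cycle, a signed sum of the $A(s)$ over the faces of $t$ vanishes.
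Thus, \eqref{eq:phi} gives $p_1\le\sum_{i\ge2}p_i-p_2p_3$. With
$S=\frac12\sum p_i$, this means $S-p_1\ge p_2p_3/2$, and \eqref{it:three}
follows.

To prove \eqref{it:split}, write $j(t)=S^2-M^2$ and
$j(t^\pm)=S_\pm^2-M_\pm^2$, where $M$ and $M_\pm$ are the largest terms. The
stacks $t^-$ and $t^+$ have one face $s_0$ in common; let $x=\phi(A(s_0))$. Let
$S_*$ be half the sum, and $M_*$ the maximum, of $\phi(A(s))$ over their
remaining faces. Then $S_*=S_-+S_+-x$ and $x\le M_\pm\le S_\pm$. Hence,
\[
S_*^2+x^2-S_-^2-S_+^2=2(S_--x)(S_+-x)\ge0,\qquad M_-^2+M_+^2\ge M_*^2+x^2,
\]
so that $j(t^-)+j(t^+)\le S_*^2-M_*^2$. Each face of $t$ is either one of the
remaining faces or the union of two of them. Let $z$ be the sum of the losses of
the faces of $t$. By \eqref{it:loss}, we have $0\le S_*-S\le z/2$, and
$S_*+S\le3n$. Since $(p+p')^2\le\max\{p,p'\}^2+3pp'$ for $p,p'\ge0$, statement
\eqref{it:loss} also gives $M^2\le M_*^2+3z$. Therefore,
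$S_*^2-M_*^2\le j(t)+5nz$.
\end{proof}

\begin{miniremark}\label{mini:scales}
Suppose $A$ is an $m$ cycle over $H$, $L\ge5$ is an integer, and $f_1,f_2,\dots$
are independent random coarsenings of period $L$. Let $A_0=A$ and
$A_k=(f_k)_\#A_{k-1}$. A given $m$ cell survives $k$ coarsenings with probability
$L^{-km}$, so almost surely $A_k=0$ for large $k$. For $k\ge1$ and $v\in\Z^n$,
let $R_k(v)$ be the box over $v$ with respect to $f_k$, and let $P_k(v)$ be the
concentric box with sides $5L$. We define
\[
\eta_k(v)=\eta(A_{k-1},P_k(v)),\qquad
\Sigma=\sum_{k\ge1}L^{km}\sum_{v\in\Z^n}\eta_k(v).
\]
\end{miniremark}

\begin{theorem}\label{thm:packing}
Suppose $A$, $L$, and $\Sigma$ are as in \ref{mini:scales}.

Then, $\E\,\Sigma\le C_L\,\M(A)$.
\end{theorem}

\begin{proof}
Let $N=L^2$ and call a stack \emph{full} if all its sides equal $N$. For an $m$
cycle $B$, let $\Phi(B)=\sum_\sigma\phi(B(\sigma))$, and let $\Upsilon(B)$ be the
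sum of the junctions of all $m-1$ cells. Let $\ell^*(B)$ and $j^*(B)$ be the sums
of the losses and of the junctions of all full stacks. Note that
$\Upsilon(B)\le C\Phi(B)$.

An $l$ cell belongs to $N^{n-l}$ full stacks. If $f$ is a random coarsening of
period $N$, then a given full stack is the stack over some cell with probability
$N^{-n}$. Hence,
\begin{equation}\label{eq:mean}
\E\,\Phi(f_\#B)=N^{-m}\Phi(B)-N^{-n}\ell^*(B),\qquad
\E\,\Upsilon(f_\#B)=N^{-n}j^*(B).
\end{equation}

For a full $m-1$ stack $t$, let $z(t)$ be the largest loss of a face of a stack
contained in $t$. Every stack with sides at most $N$ lies in a full one, so
$\sum_tz(t)\le C_L\ell^*(B)$. We cut $t$ repeatedly in two and apply
\ref{lemma:basic}\,\eqref{it:split}. As junctions are nonnegative, both
$\sum_{\tau\in t}j(\tau)$ and the junction of any stack contained in $t$ are at
most $j(t)+C_Lz(t)$. Summing over $t$ and using $5L\le N$, we obtain
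\begin{gather}
N^{n-m+1}\Upsilon(B)\le j^*(B)+C_L\ell^*(B),\label{eq:junction}\\
\sum_v\eta_{k+1}(v)\le C_L\big(\ell^*(A_k)+j^*(A_k)\big).\label{eq:etasum}
\end{gather}

Let $x_k=L^{km}\E\,\Phi(A_k)$ and $y_k=L^{km}\E\,\Upsilon(A_k)$. The first
identity in \eqref{eq:mean}, with $L$ in place of $N$, shows that $x_k$ is
nonincreasing. Thus, $x_k\le\M(A)$ and $y_k\le C\M(A)$. Applying \eqref{eq:mean}
to $B=A_k$ and $f=f_{k+2}\circ f_{k+1}$ gives
\[
L^{km}\E\,\ell^*(A_k)=N^{n-m}(x_k-x_{k+2}),\qquad
L^{km}\E\,j^*(A_k)=N^{n-m}y_{k+2}.
\]
Then \eqref{eq:junction} yields
\[
y_k\le N^{-1}y_{k+2}+C_L(x_k-x_{k+2}).
\]
Since $y_k$ is bounded and $\sum_k(x_k-x_{k+2})\le2\M(A)$, it follows that
$\sum_ky_k\le C_L\M(A)$. The conclusion now follows from \eqref{eq:etasum}.
\end{proof}

\section{Labels}

\begin{definition}\label{def:labels}
Let $F$ be the free commutative group on symbols $[h]$, one for each $h\in H$ with
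$|h|>2$. Let $\val:F\to H$ be the homomorphism with $\val[h]=h$. The
\emph{labels} are the elements $0$ and $\pm[h]$ of $F$. The \emph{error} of
$\alpha\in F$ for $a\in H$ is
\[
e(a,\alpha)=\begin{cases}
|a-\val\alpha|&\text{if $\alpha$ is a nonzero label},\\
\max\{|a|-2,0\}&\text{if $\alpha=0$},\\
\infty&\text{otherwise}.
\end{cases}
\]
We have $e(-a,-\alpha)=e(a,\alpha)$ and $e(a+b,\alpha)\le e(a,\alpha)+|b|$. Each
$a$ has a label of error $0$. If $e(a,\alpha)\le1$, then
\begin{equation}\label{eq:label}
|a|\le3\quad\text{if $\alpha=0$},\qquad
|a-\val\alpha|\le1<|a|\quad\text{if $\alpha\ne0$}.
\end{equation}

Suppose $A$ and $\Lambda$ are $m$ chains over $H$ and $F$, respectively, and $R$
is a box or a vertex. We let $e(A,\Lambda,R)$ be the maximum of
$e(A(\sigma),\Lambda(\sigma))$ over the $m$ cells meeting $R$. We call $\Lambda$
\emph{closed on $R$} if $\partial\Lambda$ vanishes on all $m-1$ cells meeting
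$R$. A cell $\sigma$ is \emph{labelled} if $\Lambda(\sigma)\ne0$, and
\emph{heavy} if $|A(\sigma)|>1$.
\end{definition}

\begin{lemma}\label{lemma:refine}
For each positive integer $N$, there is a number $\kappa_N\ge1$, depending only
on $n$ and $N$, with the following property. Suppose $A$ is an $m$ cycle over
$H$, $f$ is a coarsening, and $\Lambda'$ is an $m$ chain over $F$.

Then, there is an $m$ chain $\Lambda$ over $F$ with $f_\#\Lambda=\Lambda'$ such
that the following holds for every vertex $v$. If the box $R$ over $v$ has sides
at most $N$, $\Lambda'$ is closed on $v$, and
\[
b=e(f_\#A,\Lambda',v)+\kappa_N\,\eta(A,R)\le1,
\]
then $\Lambda$ is closed on $R$ and $e(A,\Lambda,R)\le b$.
\end{lemma}

\begin{proof}
We first suppose that $f$ collapses a single slab $\{x:c\le x_i\le c+1\}$ onto a
hyperplane $\Pi$. Each cell $\rho$ in $\Pi$ then corresponds to two copies
$\rho^-$ and $\rho^+$ and to the prism $\rho^0$ between them. The cells not
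contained in the slab correspond bijectively to those not contained in $\Pi$, and
on these we let $\Lambda$ agree with $\Lambda'$. For an $m$ cell $\sigma$ in
$\Pi$, we assign $\Lambda'(\sigma)$ to a copy on which $|A|$ is largest, and $0$
to the other copy. For an $m-1$ cell $\tau$ in $\Pi$, we define
$\Lambda(\tau^0)$ by requiring $\partial\Lambda(\tau^-)=0$. Then
$f_\#\Lambda=\Lambda'$.

Nothing changes at vertices outside $\Pi$. So suppose that $v\in\Pi$ and that
$\Lambda'$ is closed on $v$. From $f_\#\partial\Lambda=\partial\Lambda'$, we see
that $\partial\Lambda$ vanishes on the cells meeting $R$ that are not contained in
the slab. It also vanishes on $\tau^-$, hence on $\tau^+$, whenever
$v\in\tau\subset\Pi$. The remaining $m-1$ cells meeting $R$ are prisms $\rho^0$
with $v\in\rho$. On these, $\partial\Lambda$ vanishes because
$\partial\partial\Lambda(\rho^-)=0$. Thus, $\Lambda$ is closed on $R$.

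Let $A'=f_\#A$, $\beta=e(A',\Lambda',v)\le1$, and $\eta=\eta(A,R)$. We show that
the errors on $R$ are at most $\beta+C\eta$, provided $\eta$ is small in terms of
$n$. By \eqref{eq:label}, cells containing $v$ on which $|A'|\le1$ are not
labelled.

Consider an $m$ cell $\sigma$ with $v\in\sigma\subset\Pi$, and let $a$ and $a'$
be the values of $A$ on its copies, $|a|\ge|a'|$. By
\ref{lemma:basic}\,\eqref{it:loss},
\begin{equation}\label{eq:pair}
\phi(a)\phi(a')\le\eta,\qquad\phi(a)+\phi(a')\le\phi(A'(\sigma))+\eta.
\end{equation}
If $|a|\le1/2$, then $\sigma$ is not labelled and both copies have error $0$.
Otherwise $|a'|\le C\eta$, and both copies have error at most $\beta+C\eta$.

Next, consider an $m-1$ cell $\tau$ with $v\in\tau\subset\Pi$. Call the cofaces of
$\tau^-$ and $\tau^+$ other than $\tau^0$ \emph{lateral}. These are precisely the
$m$ cells over the cofaces of $\tau$.

Suppose first that $|A'|\le1/(4n)$ on all cofaces of $\tau$. Then no lateral cell
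is labelled, and $|A|\le1/n$ on each of them by \eqref{eq:pair}. As $\partial A$
and $\partial\Lambda$ vanish on $\tau^-$, we get $\Lambda(\tau^0)=0$ and
$|A(\tau^0)|\le2$. The error is $0$.

In the other case, \ref{lemma:basic}\,\eqref{it:three} applied to the stack
$\{\tau^-,\tau^+\}$ gives $p_2\ge1/C$ and $p_3\le C\eta$. By \eqref{eq:pair}, all
lateral cells are therefore unlabelled and satisfy $|A|\le C\eta$, with two
exceptions, one over each of the two largest cofaces of $\tau$. The exceptions
have error at most $\beta+C\eta$. One of $\tau^-$ and $\tau^+$ has at most one
exception as a coface, and $\partial A$ and $\partial\Lambda$ vanish on it. Hence,
up to a term of norm at most $C\eta$ in the first entry, the pair
$(A(\tau^0),\Lambda(\tau^0))$ equals $(0,0)$ or
$\pm(A(\sigma),\Lambda(\sigma))$ for an exception $\sigma$. Its error is at most
$\beta+C\eta$.

This proves the assertion for a single slab with a constant $\kappa=\kappa(n)$,
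chosen so large that $\kappa\eta\le1$ forces the required smallness of $\eta$. For
general $f$, only finitely many slabs matter, since $A$ and $\Lambda'$ have finite
support. We restore them one at a time. At most $nN$ of them pass through $R$, and
\ref{lemma:basic}\,\eqref{it:mono} bounds $\eta$ at each intermediate stage by
$\eta(A,R)$. Thus, we may take $\kappa_N=nN\kappa$.
\end{proof}

\begin{definition}\label{def:regular}
Suppose $A$ is an $m$ cycle over $H$. A box $R$ is \emph{regular} if some $m$
chain $\Lambda$ over $F$ is closed on $R$ and satisfies $e(A,\Lambda,R)\le1/2$.
Boxes contained in a regular box are regular.

Given a partition of $\Z^n$ into boxes, a vertex $w$ of a heavy cell is
\emph{exposed} unless the box containing $w$ is regular and contains all vertices
at distance $1$ from $w$.
\end{definition}

\begin{lemma}\label{lemma:plane}
Suppose $A$ is an $m$ cycle over $H$, $f$ is a coarsening, the box $R$ over a
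vertex $v$ has sides at most $N$, $\kappa_N\eta(A,R)\le1/4$, and $I$ is a type of
$m$ cells. Suppose also that $|f_\#A|\le1/(8n^2)$ on all $m$ cells containing $v$
whose type is not $I$.

Then, $R$ is regular.
\end{lemma}

\begin{proof}
Consider the $2^m$ cells of type $I$ containing $v$. As $f_\#A$ is a cycle, its
values on two of them with a common $m-1$ cell differ by at most $2n/(8n^2)$.
Hence, any two of these values differ by at most $1/4$. We give all $2^m$ cells
the same label, chosen to have error $0$ on one of them, and give all other cells
the label $0$. The resulting chain is closed on $v$ and has error at most $1/4$
there. Now apply \ref{lemma:refine}.
\end{proof}

\begin{lemma}\label{lemma:walls}
Suppose $A$ is an $m$ cycle over $H$, $\lambda\ge3$ is an integer, $L=\lambda^2$,
$R$ and $P$ are concentric boxes with sides $L$ and $5L$, and
$\kappa_L\eta(A,P)\le1/4$. Let $\mathscr Q$ be the partition into boxes given by a
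random coarsening of period $\lambda$.

Then, the expected number of exposed vertices within distance $\lambda$ of $R$ is
at most $CL^m/\lambda$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
If all cells of an $m$ stack $s$ meet $P$, then
$\sum_{\sigma\in s}\phi(A(\sigma))\le1+\ell(s)\le2$; in particular, $s$ contains
at most $C$ heavy cells. The $m$ cells of a given type meeting $P$ form
$(5L+1)^m$ such stacks. Hence,
\begin{equation}\label{eq:area}
\sum_{\sigma\text{ meets }P}\phi(A(\sigma))\le CL^m,
\end{equation}
and at most $CL^m$ heavy cells meet $P$. A given vertex is at distance $1$ from
another box of $\mathscr Q$ with probability at most $2n/\lambda$. It remains to
count, for each type $I$, the vertices of heavy cells of type $I$ that lie within
distance $\lambda$ of $R$ and in an irregular box of $\mathscr Q$.

We group the boxes of $\mathscr Q$ into larger boxes, with sides $\lambda$ in the
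directions in $I$ and $L$ in the other directions, choosing the offsets of the
grouping uniformly at random. Let $g$ be the corresponding coarsening. Each vertex
to be counted lies in an irregular large box contained in $P$.

By \ref{lemma:plane}, every such box is met by all cells of a stack $s$ which lies
over an $m$ cell with respect to $g$, has type different from $I$, and satisfies
$\phi(A(s))\ge1/C$. Each of these stacks meets $2^m$ large boxes. An $m$ cell of
type $J\ne I$ is mapped by $g$ onto an $m$ cell with probability
\[
\lambda^{-\card(J\cap I)}L^{-\card(J\setminus I)}\le\lambda^{1-m}L^{-1}.
\]
By \eqref{eq:area} and the subadditivity of $\phi$, the expected number of
irregular large boxes in $P$ is thus at most $CL^m\lambda^{1-m}L^{-1}$. The cells
of type $I$ meeting one of them form $(\lambda+1)^m$ stacks, so at most
$C\lambda^m$ of them are heavy. The expected count is therefore at most
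$CL^m\lambda/L=CL^m/\lambda$.
\end{proof}

\begin{miniremark}\label{mini:L}
We now fix $\lambda\ge3$, depending only on $n$, so that the bound in
\ref{lemma:walls} is at most $L^m/2$. From here on, $L=\lambda^2$ and
$\kappa=\kappa_L$, so that the numbers $C_L$ depend only on $n$.
\end{miniremark}

\begin{theorem}\label{thm:labels}
Suppose $f_k$, $A_k$, and $\Sigma$ belong to an outcome in \ref{mini:scales} for
which $A_k=0$ for large $k$.

Then, there are $m$ chains $\Lambda_k$ over $F$, vanishing for large $k$, with
$e(A_k(\sigma),\Lambda_k(\sigma))\le1$ for all $k\ge0$ and all $\sigma$, such that
\[
\sum_{k\ge0}L^{km}\card E_k\le C\,\Sigma.
\]
Here, $E_k$ consists of
\begin{enumerate}
\item the $m-1$ cells $\tau$ such that $\partial\Lambda_k(\tau)\ne0$ or more than
two cofaces of $\tau$ are labelled by $\Lambda_k$, and,
\item if $k\ge1$, the $m$ cells $\sigma$ such that
$(f_k)_\#\Lambda_{k-1}(\sigma)\ne\Lambda_k(\sigma)$ or more than one cell of the
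stack over $\sigma$ is labelled by $\Lambda_{k-1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first decide where accumulated errors are to be reset. For $0\le\omega<1$,
define $u_k:\Z^n\to\R$ by $u_k=\omega$ for large $k$ and
\[
u_{k-1}(w)=u_k(v)+4\kappa\eta_k(v)\quad\text{for $w\in R_k(v)$}.
\]
For $k\ge1$, let $Y_k$ be the set of $v$ for which $u_k(v)$ and
$u_k(v)+4\kappa\eta_k(v)$ have different integer parts. It contains every $v$
with $4\kappa\eta_k(v)\ge1$. For uniformly random $\omega$, the probability of
$v\in Y_k$ is at most $4\kappa\eta_k(v)$. We may therefore fix $\omega$ with
\begin{equation}\label{eq:Y}
\sum_{k\ge1}L^{km}\card Y_k\le4\kappa\Sigma.
\end{equation}

Starting from $\Lambda_k=0$ for large $k$, we construct the $\Lambda_k$ by
downward induction so that
\begin{equation}\label{eq:invariant}
e(A_k,\Lambda_k,v)\le\tfrac12\big(1+u_k(v)-\lfloor u_k(v)\rfloor\big)
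\quad\text{for all $v$}.
\end{equation}
Let $W_k$ be the set of vertices on which $\Lambda_k$ is not closed, and let
$X_k=W_k\cup Y_k$.

Given $\Lambda_k$ with $k\ge1$, we apply \ref{lemma:refine} to $A_{k-1}$, $f_k$,
and $\Lambda_k$ and call the resulting chain $\Lambda^\circ$. If $v\notin X_k$,
then $\Lambda^\circ$ is closed on $R_k(v)$. Moreover, it satisfies
\eqref{eq:invariant}, with $k-1$ in place of $k$, at all vertices of $R_k(v)$,
because the fractional part of $u_{k-1}$ there exceeds that of $u_k(v)$ by
$4\kappa\eta_k(v)$.

Let $\mathscr Q$ be a partition as in \ref{lemma:walls}, to be chosen below, and
let $\mathscr Q^*$ consist of its boxes that intersect $R_k(v)$ for some
$v\in X_k$. For each $Q\in\mathscr Q^*$, we choose a chain $\Lambda^Q$ with
$e(A_{k-1},\Lambda^Q,Q)\le1/2$ which is closed on $Q$ if $Q$ is regular. If
$\sigma$ meets some $Q\in\mathscr Q^*$, we let
$\Lambda_{k-1}(\sigma)=\Lambda^Q(\sigma)$ for one such $Q$. Otherwise, we let
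$\Lambda_{k-1}(\sigma)=\Lambda^\circ(\sigma)$; in that case, no vertex of $\sigma$
lies over $X_k$. Thus, \eqref{eq:invariant} holds for $k-1$.

Suppose $w\in W_{k-1}$. Some cell containing $w$ is labelled, hence heavy. Some
$m$ cell containing $w$ meets a box of $\mathscr Q^*$, since otherwise
$\Lambda_{k-1}$ would agree around $w$ with $\Lambda^\circ$, which is then closed
on $w$. So $w$ is within distance $\lambda$ of $R_k(v)$ for some $v\in X_k$.
Moreover, $w$ is exposed. Indeed, otherwise the cells containing $w$ would meet
only one box $Q$, this box would be regular and belong to $\mathscr Q^*$, and
$\Lambda_{k-1}$ would agree with $\Lambda^Q$ on these cells.

If $v\in X_k\setminus Y_k$, then $4\kappa\eta_k(v)<1$. By \ref{lemma:walls} and
\ref{mini:L}, such a $v$ accounts on average for at most $L^m/2$ exposed vertices.
Each $v\in Y_k$ accounts for at most $(3L)^n$. We may therefore choose
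$\mathscr Q$ so that
\[
\card W_{k-1}\le\tfrac12L^m\card W_k+(3L)^n\card Y_k.
\]
This completes the induction. Multiplying by $L^{(k-1)m}$, summing over $k$, and
using \eqref{eq:Y}, we get $\sum_{k\ge0}L^{km}\card W_k\le C\Sigma$.

Finally, we count $E_k$. If $\partial\Lambda_k(\tau)\ne0$, then $\tau$ has a
vertex in $W_k$. If $(f_k)_\#\Lambda_{k-1}$ differs on $\sigma$ from
$\Lambda_k=(f_k)_\#\Lambda^\circ$, then $\sigma$ is within distance $C$ of $X_k$.
If $\tau$ has three labelled cofaces, then $j(\tau)\ge(1-\exp(-1))^3>1/4$ by
\ref{lemma:basic}\,\eqref{it:three}, so $\tau$ meets $R_{k+1}(v)$ for some
$v\in Y_{k+1}$. Likewise, if the stack over $\sigma$ contains two labelled cells,
then its loss exceeds $1/4$, so the vertices of $\sigma$ lie in $Y_k$. The
conclusion follows.
\end{proof}

\section{Cubical cycles}

In this section and the next, $(G,K)$ is admissible with bounds
$(\delta,\Delta)$, $m\ge1$, and
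\[
\gamma=\log(2+\Delta/\delta).
\]

\begin{theorem}\label{thm:cubical}
Suppose $m<n$ and $A$ is an $m$ cycle over $G/K$ in the sense of
\ref{mini:cells}.

Then, there is an $m$ cycle $Z$ over $G$ with $q\circ Z=A$ and
$\M(Z)\le C\gamma\M(A)$.
\end{theorem}

\begin{proof}
Let $r_i=4^{i-1}L^{-n}\delta$, and let $\nu$ be the least nonnegative integer with
$r_\nu\ge\Delta$. Then $\nu+1\le C\gamma$. For $i=0,\dots,\nu$, we apply
\ref{mini:scales} to $H=G/K$ with the norm $|\cdot|/r_i$, using the same random
coarsenings for all $i$, and call the resulting sums $\Sigma^i$. By
\ref{thm:packing}, there is an outcome with $A_k=0$ for large $k$ and
\begin{equation}\label{eq:levels}
\sum_{i=0}^\nu r_i\Sigma^i\le C\gamma\M(A).
\end{equation}
Let $\Lambda_k^i$ and $E_k^i$ be given by \ref{thm:labels}, and put
$\Lambda_k^{\nu+1}=0$. By \eqref{eq:label}, we have
$|A_k-\val\Lambda_k^i|\le3r_i$ for $i\le\nu$. On cells labelled by $\Lambda_k^i$,
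we have $|A_k-\val\Lambda_k^i|\le r_i<|A_k|$. Since $r_{i+1}>3r_i$, every cell
labelled by $\Lambda_k^{i+1}$ is labelled by $\Lambda_k^i$.

\emph{Lifts at each scale.} For each pair of labels $\alpha$ and $\beta$ of levels
$i$ and $i+1$, we choose $\xi_i(\alpha,\beta)\in G$ with
\[
q(\xi_i(\alpha,\beta))=\val\alpha-\val\beta,\qquad
|\xi_i(\alpha,\beta)|\le2|\val\alpha-\val\beta|.
\]
As labels lie in free groups, $(0,0)$ is the only pair equal to its negative. So we
may arrange that $\xi_i(-\alpha,-\beta)=-\xi_i(\alpha,\beta)$. Let
$T_k^i=\xi_i(\Lambda_k^i,\Lambda_k^{i+1})$, let $T_k^*$ be the cellwise lift of
$A_k-\val\Lambda_k^0$ of norm at most $3r_0$, and define
\[
T_k=T_k^*+\sum_{i=0}^\nu T_k^i.
\]
Then $q\circ T_k=A_k$. We have $|T_k^*|\le|A_k|$, $|T_k^\nu|\le4|A_k|$, and
$|T_k^i|\le30r_i$ for $i<\nu$. Also, $T_k^i$ vanishes where $|A_k|\le r_i$.
Hence, $|T_k|\le45|A_k|$.

\emph{Their defects.} The chains
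\[
D_k=\partial T_k\quad(k\ge0),\qquad D_k'=(f_k)_\#T_{k-1}-T_k\quad(k\ge1)
\]
take values in $K$. Each value is a signed sum of at most $L^n$ values of $T_k$
and $T_{k-1}$.

We claim that the terms coming from level $l$ cancel on a cell belonging to none
of the sets $E_k^i$ with $i\ge l$. On an $m-1$ cell of this kind, either no
coface is labelled at level $l$, or exactly two are. In the latter case, the pairs
$(\Lambda_k^l,\Lambda_k^{l+1})$ on these two cofaces, taken with their incidence
signs, are opposite, and $\xi_l$ is odd. On an $m$ cell $\sigma$ of this kind, at
most one cell over $\sigma$ is labelled at level $l$. If there is one, it carries
the same pair of labels as $\sigma$. If there is none, both labels of $\sigma$
vanish. This proves the claim.

Now consider the value of $D_k$ or $D_k'$ on a cell. If the cell lies in no
$E_k^i$, the value has norm at most $3L^nr_0<\delta$, so it vanishes. Otherwise,
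let $i$ be the largest index such that the cell lies in $E_k^i$. If $i<\nu$, the
claim bounds the norm of the value by $Cr_i$. If $i=\nu$, the norm is at most
$C\Delta\le Cr_\nu$. Here, we use that the value lies in $K$ if the norm is bounded
by $\Delta$ on $K$, and that $|T_k|\le45\Delta$ if it is so bounded on $G/K$. By
\ref{thm:labels} and \eqref{eq:levels},
\begin{equation}\label{eq:defects}
\sum_{k\ge0}L^{km}\M(D_k)+\sum_{k\ge1}L^{km}\M(D_k')\le C\gamma\M(A).
\end{equation}

\emph{Filling the defects.} In one dimension, for
$f(z)=\lfloor(z-a)/L\rfloor$, let $\sd$ send the vertex $v$ to $Lv+a$ and the edge
$[v,v+1]$ to the path from $Lv+a$ to $Lv+L+a$. Let $h$ send the vertex $z$ to the
path from $Lf(z)+a$ to $z$, and edges to $0$. Then $\sd$ is a chain map and
$\partial h+h\partial=\mathrm{id}-\sd\circ f_\#$. Taking tensor products, we
obtain operators $\sd_k$ and $h_k$ with the same properties for $f_k$. They have
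integer coefficients and satisfy $\M(\sd_kX)=L^m\M(X)$ for $m$ chains $X$ and
$\M(h_kX)\le C\M(X)$ for all chains $X$.

Define $m$ chains over $K$ by $V_k=0$ for large $k$ and
\[
V_{k-1}=\sd_k(V_k+D_k')+h_kD_{k-1}.
\]
If $\partial V_k=D_k$, then $\partial(V_k+D_k')=(f_k)_\#D_{k-1}$, whence
$\partial V_{k-1}=D_{k-1}$. Thus, $\partial V_0=\partial T_0$, and
$\M(V_0)\le C\gamma\M(A)$ by \eqref{eq:defects}. We take $Z=T_0-V_0$.
\end{proof}

\section{Integral chains}

\begin{lemma}\label{lemma:cycles}
Suppose $A\in\I_m(\R^n,G/K)$ is simple and $\partial A=0$.

Then, there is a simple $Z\in\I_m(\R^n,G)$ with $q_*Z=A$, $\partial Z=0$, and
$\M(Z)\le C\gamma\M(A)$.
\end{lemma}

\begin{proof}
As $A$ bounds its cone, $A=\sum(\partial V_i)\cdot q(g_i)$ with finitely many
$V_i\in\I_{m+1}(\R^n)$ and $g_i\in G$. We may assume $A\ne0$, and hence $m<n$.

Call an integral current \emph{tame} if it is a finite sum of images of integral
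polyhedral chains under diffeomorphisms of class $1$. Tame currents are $\N$ dense
among integral currents by \cite[4.2.20]{Fed69}. Boundaries of tame currents are
tame, and the support of a tame $l$ dimensional current has finite $\mathscr H^l$
measure. Replacing the $V_i$ by tame currents changes
$Z_0=\sum(\partial V_i)\cdot g_i$ by a simple cycle of arbitrarily small mass,
which can be added back at the end. So we may assume that the $V_i$ are tame.

By (d) of Section \ref{sec:notation}, $Z_0$ differs by a rectifiable $K$ chain
from a chain of mass at most $2\M(A)$. By (b), there is thus a finite sum $Y$ of
tame currents multiplied by members of $K$ such that $T=Z_0-Y$ satisfies
\[
q_*T=A,\qquad\partial T=-\partial Y,\qquad\M(T)\le3\M(A).
\]
Write $T=\sum Q_i\cdot g_i'$ with tame $Q_i$.

For $0<\epsilon<1$, let $\psi:\R\to\R$ be continuous, equal to $z$ within distance
$(1-\epsilon)/2$ of each integer $z$, and affine on the remaining intervals. For
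$r>0$ and $a\in[0,1]^n$, define
\[
\Psi(x)_l=r\big(\psi(x_l/r-a_l)+a_l\big)\quad\text{for $l=1,\dots,n$}.
\]
Then $|\Psi(x)-x|\le n^{1/2}r$. Let $W$ be the simple $K$ chain swept out by
$\partial Y$ under the affine homotopy from the identity to $\Psi$, so that
$\partial W=\Psi_\#\partial Y-\partial Y$. For fixed $x$ and uniformly random $a$,
the differential of $\Psi$ at $x$ exists almost surely. It is diagonal, with
independent nonnegative entries of mean $1$. We estimate Jacobians by sums of
products of these entries and use Fubini's theorem. This shows that $\M(\Psi_\#T)$
and $\M(W)$ are bounded by functions of $a$ with means at most $C\M(T)$ and
$Cr\M(\partial Y)$, whatever $\epsilon$ is. We fix $r$ with
$r\M(\partial Y)\le\M(A)$.

Call the coordinate $x_l$ of a point critical if $x_l/r-a_l\in\Z+\frac12$. For
almost all $a$, no point of $\spt Q_i$ has $m+1$ critical coordinates, and no point
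of $\spt\partial Q_i$ has $m$ of them. For such $a$ and all small $\epsilon$,
compactness shows that $\Psi$ maps $\spt Q_i$ into the $m$ skeleton, and
$\spt\partial Q_i$ into the $m-1$ skeleton, of the grid $r(\Z^n+a)$. The
probability of this tends to $1$ as $\epsilon\to0$. We may thus choose $\epsilon$
and $a$ such that it holds for all $i$ and
\[
\M(\Psi_\#T)+\M(W)\le C\M(A).
\]

By the constancy theorem \cite[4.1.31]{Fed69}, each $\Psi_\#Q_i$ is an integer
combination of cells of the grid. So $T'=\Psi_\#T$ is a cubical chain, and
$q_*T'=\Psi_\#A$ is a cycle. After rescaling, \ref{thm:cubical} gives a cubical
cycle $Z'$ with $q_*Z'=q_*T'$ and $\M(Z')\le C\gamma\M(A)$. The $K$ chain
$T'-Z'+W$ has boundary $-\partial Y=\partial T$. We take $Z=T-(T'-Z'+W)$.
\end{proof}

\begin{lemma}\label{lemma:simple}
Suppose $A\in\I_m(\R^n,G/K)$ is simple.

Then, there is a simple $Z\in\I_m(\R^n,G)$ with $q_*Z=A$,
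$\M(Z)\le C\gamma\M(A)$, and $\M(\partial Z)\le C\gamma\M(\partial A)$.
\end{lemma}

\begin{proof}
By \ref{lemma:cycles}, we may assume $\partial A\ne0$. Let
$c=\M(A)/\M(\partial A)$. Let $x_0$ and $p$ be the projections of $\R\times\R^n$
onto its factors. The simple cycle
\[
\partial([0,c]\times A)=[c]\times A-[0]\times A-[0,c]\times\partial A
\]
has mass at most $3\M(A)$. By \ref{lemma:cycles}, it equals $q_*X$ for a simple
cycle $X$ with $\M(X)\le C\gamma\M(A)$. By slicing, there is $0<y<c$ such that
$X'=X\restrict\{x_0>y\}$ is simple and $\M(\partial X')\le2\M(X)/c$. We take
$Z=p_\#X'$. Then $q_*Z=p_\#([c]\times A-[y,c]\times\partial A)=A$.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose $B$ is a closed ball in $\R^n$.

Then, the following two statements hold.
\begin{enumerate}
\item\label{it:lift} If $A\in\I_m(\R^n,G/K)$ is supported in $B$, then $A=q_*Z$
for some $Z\in\I_m(\R^n,G)$ supported in $B$ with
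\[
\M(Z)\le C\gamma\M(A),\qquad\M(\partial Z)\le C\gamma\M(\partial A).
\]
\item\label{it:kernel} If $S\in\I_m(\R^n,G)$ is supported in $B$ and $q_*S=0$,
then $S\in\I_m(\R^n,K)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By retraction, the chain $Z$ in \ref{lemma:simple} may be taken in $B$ whenever
$A$ lies in $B$.

To prove \eqref{it:lift}, we may assume $A\ne0$. By (b) of Section
\ref{sec:notation}, we can write $A=\sum_{i=1}^\infty A_i$ with simple chains $A_i$
in $B$ such that
\[
\sum_i\M(A_i)\le2\M(A),\qquad\sum_i\M(\partial A_i)\le2\M(\partial A).
\]
If $\partial A=0$, this is done by approximating the cone over $A$ and taking
boundaries. We lift each $A_i$ by \ref{lemma:simple} and add up the lifts.

To prove \eqref{it:kernel}, choose simple $S_i$ in $B$ with $\N(S_i-S)\to0$. Then
$\N(q_*S_i)\to0$. So \ref{lemma:simple} gives simple $Z_i$ in $B$ with
$q_*Z_i=q_*S_i$ and $\N(Z_i)\to0$. The sequence
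\[
\I_m(\R^n)\otimes K\to\I_m(\R^n)\otimes G\to\I_m(\R^n)\otimes(G/K)
\]
is exact. By (c), applied to $G/K$, each $S_i-Z_i$ is therefore a simple $K$
chain. These chains converge to $S$ in $\N$, so $S\in\I_m(\R^n,K)$.
\end{proof}

\begin{corollary}\label{cor:fill}
Suppose $S\in\I_m(\R^n,G)$ and $q_*\partial S=0$.

Then, there is $R\in\I_m(\R^n,K)$ with $\partial R=\partial S$ and
$\M(R)\le C\gamma\M(S)$.
\end{corollary}

\begin{proof}
Lift the cycle $q_*S$ to a cycle $Z$ by \ref{thm:main}\,\eqref{it:lift} and apply
\ref{thm:main}\,\eqref{it:kernel} to $R=S-Z$.
\end{proof}

\begin{corollary}\label{cor:exact}
Suppose $U$ is an open subset of $\R^n$ and $l$ is a nonnegative integer.

Then, the following sequences are exact:
\begin{gather*}
0\to\I_l^\loc(U,K)\to\I_l^\loc(U,G)\to\I_l^\loc(U,G/K)\to0,\\
0\to\mathscr F_l^\loc(U,K)\to\mathscr F_l^\loc(U,G)\to
\mathscr F_l^\loc(U,G/K)\to0.
\end{gather*}
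\end{corollary}

\begin{proof}
The corresponding sequence for $\mathscr R_l^\loc$ is exact by (d) of Section
\ref{sec:notation}. This includes the first sequence for $l=0$. For $l\ge1$, take
a locally finite family of closed balls $B_i$ in $U$ whose concentric halves cover
$U$. By successive slicing, each locally integral chain in $U$ is the sum of
restrictions of itself that are integral and supported in the $B_i$. Such pieces
may be regarded as chains in $\R^n$ or in $U$, see \cite[5.18]{MS}. We apply
\ref{thm:main} to each piece and sum. This proves exactness of the first sequence.

By its definition in \cite[8.1]{MS}, $\mathscr F_l^\loc(U,G)$ is the cokernel of
the injective map
\[
\I_{l+1}^\loc(U,G)\to\mathscr R_l^\loc(U,G)\times\mathscr R_{l+1}^\loc(U,G),
\qquad T\mapsto(-\partial T,T).
\]
So the second sequence is exact by the snake lemma.
\end{proof}

\begin{corollary}\label{cor:series}
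Suppose $H$ is a normed commutative group with $\delta\le|h|\le\Delta$ for
$0\ne h\in H$, and $A\in\I_m(\R^n,H)$.

Then, $A=\sum_hQ_h\cdot h$, where $h$ ranges over a countable subset of $H$,
$Q_h\in\I_m(\R^n)$, and
\[
\sum_h|h|\,\M(Q_h)\le C\gamma\M(A),\qquad
\sum_h|h|\,\M(\partial Q_h)\le C\gamma\M(\partial A).
\]
In particular, $A$ is simple if $H$ is finite.
\end{corollary}

\begin{proof}
Let $G$ be the free commutative group on the nonzero members of $H$, normed by
$\sum_h|d_h|\,|h|$ for coordinates $d_h\in\Z$. Let $K$ be the kernel of the
canonical map onto $H$. Then $G/K$ is isometric to $H$, and $(G,K)$ is admissible
with bounds $(\delta,\Delta)$. Take $Z$ from \ref{thm:main}, and let $Q_h$ be its
images under the Lipschitz homomorphisms $d_h$. The two sums equal $\M(Z)$ and
$\M(\partial Z)$.
\end{proof}

\section{Classical coefficient groups}

\begin{theorem}\label{thm:ratio}
Suppose $m\ge1$, $T$ is an $m$ dimensional normal current in $\R^n$, and
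$\partial T\in\I_{m-1}(\R^n)$.

Then, there is $R\in\I_m(\R^n)$ with $\partial R=\partial T$ and
$\M(R)\le C\,\M(T)$.
\end{theorem}

\begin{proof}
Assume $T\ne0$. For $\epsilon>0$, the deformation theorem \cite[4.2.9]{Fed69}
writes any normal current $X$ as $P+X'+\partial Y$. Here, $P$ is real polyhedral,
$X'$ and $Y$ are normal, all are supported within distance $2n\epsilon$ of
$\spt X$, and
\[
\M(P)\le C(\M(X)+\epsilon\M(\partial X)),\qquad
\M(X')\le C\epsilon\M(\partial X).
\]
We apply this to $T$ and then to the successive remainders $X'$, choosing the
$i$-th value of $\epsilon$ at most $2^{-i}$ and so small that
$C\epsilon\M(\partial X)\le2^{-i}\M(T)$. We obtain real polyhedral chains $P_i$ in
a fixed ball such that $S=\sum P_i$ satisfies $\partial S=\partial T$ and
$\sum\M(P_i)\le C\M(T)$.

Both $S$ and $\partial S$ are rectifiable with real multiplicities; in the
terminology of \cite{MS}, they have positive densities. By \cite[6.1]{MS}, the
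compactly supported flat chains with this property are precisely the members of
$\I_m(\R^n,\R)$, with the same mass and boundary. Now apply \ref{cor:fill} to the
pair $(\R,\Z)$.
\end{proof}

\begin{corollary}\label{cor:flat}
Suppose $m\ge0$, $B$ is a closed ball in $\R^n$, and $\mathbf F_B$ and
$\mathscr F_B$ are the real and the integral flat norm of
\cite[4.1.12, 4.1.24]{Fed69}.

Then, $\mathbf F_B(T)\le\mathscr F_B(T)\le C\,\mathbf F_B(T)$ for
$T\in\mathscr F_{m,B}(\R^n)$. In particular, $\mathscr F_{m,B}(\R^n)$ is closed in
$\mathbf F_{m,B}(\R^n)$.
\end{corollary}

\begin{proof}
The first inequality is clear. Integral currents are $\mathscr F_B$ dense in the
complete group $\mathscr F_{m,B}(\R^n)$, so it suffices to prove the second for
integral $T$. Write $T=X+\partial Y$ with normal currents $X$ and $Y$ such that
$\M(X)+\M(Y)\le2\mathbf F_B(T)$. The normal current
\[
[0,1]\times X+[1]\times Y-[0]\times Y=[0,1]\times T+\partial([0,1]\times Y)
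\]
in $\R\times\R^n$ has mass at most $4\mathbf F_B(T)$. By \ref{thm:ratio}, there is
an integral current $R$ with $\partial R=\partial([0,1]\times T)$ and
$\M(R)\le C\mathbf F_B(T)$.

With $x_0$ and $p$ as in the proof of \ref{lemma:simple}, choose $0<y<1$ such that
$R'=R\restrict\{x_0>y\}$ is integral and the slice of $R$ at $y$ has mass at most
$2\M(R)$. Up to sign, $T-\partial p_\#R'$ is the image of that slice under $p$.
Retracting onto $B$, we conclude $\mathscr F_B(T)\le3\M(R)$.
\end{proof}

\begin{remark}\label{remark:modd}
For the pair $(\Z,d\Z)$, we may take $\delta=d$ and $\Delta=d/2$. By
\ref{thm:main}, every integral chain $A$ modulo $d$ is the reduction of an
integral current $Z$ with $\M(Z)\le C\M(A)$ and
$\M(\partial Z)\le C\M(\partial A)$, where $C$ does not depend on $d$. This
contains \cite[Theorem 1.1 and Corollary 1.5]{You18}.
\end{remark}

\section{Optimality}

Let $G$ be the group of cubical $1$ chains over $\Z$ in the plane, with norm
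$|g|=\M(g)$, and let $K$ be the subgroup of cycles. For an integer $N\ge2$, let
$G_N$ be the same group with the norm $\min\{|g|,N^4\}$. The pair $(G_N,K)$ is
admissible with bounds $(4,N^4)$.

\begin{theorem}\label{thm:optimal}
Suppose $N\ge2$ and $G'$ is $G$ or $G_N$.

Then, there is a cycle $A\in\I_1(\R^2,G'/K)$ with $\M(A)\le14N^2$ such that every
cycle $Z\in\I_1(\R^2,G')$ with $q_*Z=A$ satisfies $\M(Z)\ge(\log N-26)N^2$.
\end{theorem}

\begin{proof}
Let $\sigma$ range over the unit squares of $[0,N]^2$, let $c_\sigma$ be their
centres, let $c=(-N,0)$, and define the zero dimensional $K$ chain
\[
B=\sum_\sigma([c]-[c_\sigma])\cdot\partial\sigma.
\]
Expand $B$ in the basis of $G$ formed by the edges. The component of each interior
edge bounds a segment of length $1$. The component of each of the $4N$ boundary
edges bounds a segment of length at most $3N$. So $B=\partial S$ for a simple $G$
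chain $S$ with $\M(S)\le14N^2$. Let $A=q_*S$. As truncating the norm does not
increase mass, it suffices to treat $G'=G_N$.

Each $k\in K$ bounds a unique cubical $2$ chain, which we regard as an integer
valued function $u_k$ on $\R^2$. Let
\[
\Theta(x,k)=\int u_k(y)\log|y-x|\ud y.
\]
This function is additive in $k$ and of class $1$ in $x$. The unit vector field
$y\mapsto(y-x)/|y-x|$ has divergence $1/|y-x|$. The Gauss--Green theorem on the
superlevel sets of $|u_k|$ therefore gives
\[
|\mathrm D_x\Theta(x,k)|\le\int\frac{|u_k(y)|}{|y-x|}\ud y\le|k|.
\]
Define $\Theta(\sum[x]\cdot k_x)=\sum\Theta(x,k_x)$. For a simple $K$ chain $R$ of
dimension one, $\Theta(\partial R)$ is the integral over $R$ of the tangential
derivative of $\Theta(\cdot,k)$, with $k$ the coefficient of $R$ at the point in
question. So $\Theta(\partial R)$ is at most the mass of $R$ computed with the
untruncated norm. On the other hand, $\Theta(c,\partial\sigma)\ge\log N$ and
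$\Theta(c_\sigma,\partial\sigma)\le0$, so $\Theta(B)\ge N^2\log N$.

Now let $Z$ be as in the statement. By \ref{thm:main}\,\eqref{it:kernel},
$R=S-Z$ is an integral $K$ chain with $\partial R=B$. We show that
$\M(R)\ge N^2\log N-24N$, where mass refers to the truncated norm. We may assume
$\M(R)<N^3$. We may also assume that $R$ is simple, by approximation, because
nonzero zero dimensional $K$ chains have mass at least $4$.

The set $E$ where the coefficient of $R$ has untruncated norm greater than $N^4$
satisfies $\mathscr H^1(E)\le1/N$. Choose open sets $O_1,O_2\subset\R$ of measure
at most $2/N$ containing the two coordinate projections of $E$. Let $\Psi(x)_i$ be
the integral from $0$ to $x_i$ of the characteristic function of
$\R\setminus O_i$. Then $\Lip\Psi\le1$, $|\Psi(x)-x|\le3/N$, and $\Psi$ is locally
constant near $E$. So the untruncated mass of $\Psi_\#R$ is at most $\M(R)$, and
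\[
\M(R)\ge\Theta(\Psi_\#B)\ge\Theta(B)-2N^2\cdot4\cdot3/N\ge N^2\log N-24N.
\]
Since $24N\le12N^2$ and $\M(Z)\ge\M(R)-14N^2$, the conclusion follows.
\end{proof}

\begin{remark}
Taking $G'=G_N$ shows that the order of the factor $\log(2+\Delta/\delta)$ in
Theorem A is optimal. Taking $G'=G$ shows that no estimate of this kind holds for
arbitrary discrete subgroups.
\end{remark}

\end{document}
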